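\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Rational dilation in several variables]
{Rational dilation in several variables - geodesics and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to biholomorphism, all domains in two or more complex variables that occur as a component of the interior of a rationally convex compact set on which rational dilation holds. For a bounded open convex set $L\subset\C$, let $\G_L=\{(\beta+\bar\beta p,p):\beta\in L,\ |p|<1\}$. The unit disk gives the symmetrized bidisk. We prove three theorems, the last being the main one.
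\begin{enumerate}
\item The Dilation Theorem: rational dilation holds on $\overline{\G_L}$.
\item The Geodesic Theorem: in several variables, rational dilation forces the dimension to be two and forces complex geodesics to exist through every interior point.
\item The Classification Theorem: every component of the interior is then biholomorphic to the bidisk or to some $\G_L$. Nothing is assumed about its boundary, topology, symmetries or invariant metrics.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classification}
Let $X\subset\C^d$ be compact and rationally convex, and let $R(X)$ be the uniform closure of the rational functions with poles off $X$.

\begin{defn}
Rational dilation holds on $X$ if every contractive unital representation of $R(X)$ on a Hilbert space is completely contractive.
\end{defn}

By Arveson's theorem \cite{Arv}, this says that every commuting tuple having $X$ as a spectral set dilates to a normal tuple with spectrum in the Shilov boundary. The property holds on the closed bidisk \cite{Ando} and on the closure of the symmetrized bidisk $\G$ \cite{AY}. It underlies Agler's realization formula on the bidisk \cite{Ag90}, and the realization, interpolation and extension theorems of Bhattacharyya and Sau on $\G$ \cite{BS}. The rational dilation problem asks where else it holds.

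In one variable it holds on an annulus \cite{Ag85} and fails on triply connected domains \cite{AHR,DM05}. In several variables it fails on the tridisk \cite{Par70}, on all norm balls of dimension at least three \cite{Pau,Pis}, on many two dimensional balls \cite{MPV,GMMR}, and on strongly pseudoconvex domains \cite{Mey}. It was recently shown to fail on the tetrablock \cite{MR}, the pentablock \cite{Penta} and the higher symmetrized polydisks \cite{Sym}. On the positive side, Kosi\'nski and McCarthy \cite{KM2} have proved a complete And\^o inequality on the surface $x+y+z=xy+yz+zx$ in $\D^3$. Each of these results concerns a particular domain or class of domains. Here we treat all domains at once.

For a nonempty bounded open convex set $L\subset\C$, put
$$\G_L=\{(\beta+\bar\beta p,\ p):\beta\in L,\ p\in\D\}.$$
Thus $\G_\D=\G$. Our main result is the following.

\vspace*{3mm}
\noindent\textbf{Classification Theorem.} {\em Let $d\ge2$, let $X\subset\C^d$ be a rationally convex compact set on which rational dilation holds, and let $\Omega$ be a component of the interior of $X$. Then $d=2$, and $\Omega$ is biholomorphic to $\D^2$ or to some $\G_L$. Conversely, each of these domains occurs.}
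\vspace*{3mm}

In particular $\Omega$ is contractible, so Agler's annulus theorem has no counterpart in several variables. The exclusion of $d\ge3$ takes a few lines. The substance of the theorem is the case $d=2$.

\subsection{Geodesics}
The difficulty is that nothing is known in advance about the extremal functions of $\Omega$ or about the analytic disks in it. We have to construct the disks out of the dilation hypothesis.

Let $\cS$ be the set of holomorphic maps $\Omega\to\D$ that are locally uniform limits of functions in the unit ball of $R(X)$. For $z\in\Omega$, let $\cS_z$ be the compact set of those which vanish at $z$, and put
$$B_z=\{d\psi(z):\psi\in\cS_z\},\qquad \|v\|=\max_{u\in B_z}|u(v)|.$$
This is the Carath\'eodory metric of $R(X)$. A \emph{geodesic} is a holomorphic map $\gamma:\D\to\Omega$ with a left inverse in $\cS$. Let $\cQ_z$ be the set of positive semi-definite Hermitian forms on covectors that are at most $1$ on $B_z$. It contains $Q_v(u)=|u(v)|^2$ whenever $\|v\|\le1$.

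\vspace*{3mm}
\noindent\textbf{Geodesic Theorem.} {\em Under the hypotheses of the Classification Theorem, $d=2$ and the following hold at every $z\in\Omega$.
\begin{enumerate}
\item Every $Q\in\cQ_z$ is dominated by a convex combination of forms $Q_v$ with $\|v\|\le1$.
\item If $\|v\|=1$ and $u(v)=1$ for two different $u\in B_z$, then $v$ is tangent to a geodesic.
\end{enumerate}}
\vspace*{3mm}

Part (1) is a form of the $2$-summing property \cite{AFJS}, whose relevance to dilation at the centre of a norm ball goes back to \cite{BM}. Part (2) is special to dimension two, since an annulus has no geodesics.

\subsection{Dilation}
The converse half of the classification is And\^o's theorem together with the following.

\vspace*{3mm}
\noindent\textbf{Dilation Theorem.} {\em The closure $\Gamma_L$ of $\G_L$ is polynomially convex, its interior is $\G_L$, and rational dilation holds on it.}
\vspace*{3mm}

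This needs no new method. The proof is the fundamental operator argument of \cite{BPSR}, which was used for one particular non-circular $L$ in \cite{KM2}.

Section 2 proves the Dilation Theorem and Section 3 the Geodesic Theorem. After that no operators appear. Section 4 studies how geodesics vary, and Section 5 shows that some of them form the halves of a family of real lines in a projective plane.

Several ideas come from earlier work. Square-zero representations are due to Parrott \cite{Par70}. Anticommuting matrices are a familiar way to separate contractive from completely contractive maps, see \cite{Pau,Pis}. Agler \cite{AgInv} obtained extremal disks in convex domains from dilations. Families of fractional linear functions sharing a geodesic appear in \cite{KM1}, where algebraic Carath\'eodory sets in the polydisk are classified.

\section{Proof of the Dilation Theorem}

The interior of $\Gamma_L=\{(\beta+\bar\beta p,p):\beta\in\bar L,\ |p|\le1\}$ is clearly $\G_L$. After an affine change of coordinates, $0\in L$. Let $L^\circ=\{a:\re\bar a\beta<1\text{ for all }\beta\in\bar L\}$. For $a\in L^\circ$, the function $2-\bar as$ has no zero on $\Gamma_L$. As $L^\circ$ is starlike, Runge's theorem makes its reciprocal a uniform limit of polynomials. Moreover,
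\begin{equation}\label{id}
|2-\bar as|^2-|2p-as|^2=4\big(1-|p|^2-\re\bar a(s-\bar sp)\big).
\end{equation}
So $\varphi_a=(2p-as)/(2-\bar as)$ has modulus at most $1$ on $\Gamma_L$.

At a point $(s,p)$ of the polynomial hull, $|p|\le1$, $\bar as\ne2$ and \eqref{id} is non-negative for all $a\in L^\circ$. If $|p|<1$, this gives $(s-\bar sp)/(1-|p|^2)\in\bar L$. If $|p|=1$, it gives $s=2t\sqrt p$ with $t$ real, and either $t=0$ or $\sqrt p/t\notin L^\circ$. Hence $t=\re(\beta/\sqrt p)$ for some $\beta\in\bar L$. In both cases $(s,p)\in\Gamma_L$.

Let $\Gamma_L$ be a spectral set for $(S,P)$ and put $D=(I-P^*P)^{1/2}$. Since $\|\varphi_a(S,P)\|\le1$, we have $\re\bar a(S-S^*P)\le D^2$ for $a\in L^\circ$. Thus $S-S^*P=DFD$, where $F$ acts on $\overline{\operatorname{ran}}\,D$ and has numerical range in $\bar L$. Multiplying on the left by $D$ verifies that $DS=FD+F^*DP$.

Let $(S',P')$ be the pair induced on the Hilbert space of the seminorm $\lim\|P^nh\|$. The isometry $h\mapsto(DP^nh)_{n\ge0}\oplus[h]$ identifies $(S,P)$ with a restriction of $(F+F^*T,T)\oplus(S',P')$, where $T$ is the backward shift. The first summand dilates to multiplication by $(F+F^*p,p)$ over $p\in\T$. This is a normal pair with spectrum in $\Gamma_L$, because $(F+F^*p)/\sqrt p$ is self-adjoint. For the second summand, $\Gamma_L$ is a spectral set, $P'$ is an isometry and $S'=S'^*P'$. These properties pass to the minimal unitary extension of $P'$, on which $S'$ becomes normal. The spectrum lies in $\Gamma_L$ by polynomial convexity. So both summands are completely contractive. \qed

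\section{Proof of the Geodesic Theorem}

From now on, $X$ and $\Omega$ are as in the Classification Theorem. Fix $z\in\Omega$, and write $B=B_z$, $\cQ=\cQ_z$, $\fm=\{f\in R(X):f(z)=0\}$ and $df=df(z)$. Composing with automorphisms of $\D$ shows two things. Each $\psi\in\cS_z$ is a limit of functions in the unit ball of $\fm$. A unital representation is contractive as soon as it is contractive on $\fm$. In particular, a linear matrix valued map $A$ with $\|A(u)\|\le1$ on $B$ gives a contractive representation
\begin{equation}\label{parrott}
f\mapsto f(z)I+\begin{pmatrix}0&A(df)\\0&0\end{pmatrix}.
\end{equation}
We shall make repeated use of the matrix
$$\Theta(a,b,c)=\begin{pmatrix}0&c&a\\-c&0&b\\-a&-b&0\end{pmatrix}=a\Theta_1+b\Theta_2+c\Theta_3,$$
whose norm is the Euclidean norm of $(a,b,c)$.

\subsection{The realization formula}
We quote the realization theorem for a compact family of test functions, see \cite{DM07} and, for matrix values, \cite{BG}. For the family $\cS_z$ it reads as follows. Let $F$ be a square matrix valued function on $\Omega$. Suppose $\|F(T)\|\le1$ for every jointly diagonalizable matrix tuple $T$ which has its eigenvalues in $\Omega$ and makes all $\psi(T)$, $\psi\in\cS_z$, contractive. Then
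$$F=\mathsf A+\mathsf B\Psi(I-\mathsf D\Psi)^{-1}\mathsf C,\qquad \Psi(w)=\int_{\cS_z}\psi(w)\,dE(\psi),$$
where $E$ is a spectral measure and $\left(\begin{smallmatrix}\mathsf A&\mathsf B\\\mathsf C&\mathsf D\end{smallmatrix}\right)$ is unitary.

By rational dilation, this applies to $F=\Theta(\sum\psi_jb_j)$ whenever $\psi_j\in\cS_z$ and the vectors $b_j\in\C^3$ satisfy $|\sum t_jb_j|\le1$ for all $|t_j|\le1$. Here $\mathsf A=0$, so $\mathsf C$ and $\mathsf B^*$ are isometries. With $\mathsf G=(I-\mathsf D\Psi)^{-1}\mathsf D$, we have
\begin{equation}\label{real}
F=\mathsf B\Psi\mathsf C+F',\qquad F'=\mathsf B\Psi\mathsf G\Psi\mathsf C,\qquad \mathsf G\mathsf B^*=0,\qquad\mathsf C^*\mathsf G=0.
\end{equation}

\begin{lem}\label{complete}
We have $d=2$. Every path of finite $\|\cdot\|$-length is relatively compact in $\Omega$. Consequently, a holomorphic disk in $X$ which meets $\Omega$ lies in $\Omega$.
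\end{lem}

\begin{proof}
Let $\Lambda$ consist of three Taylor coefficients at $z$ such that $\Lambda(\cS_z)$ spans $\C^3$. By John's ellipsoid theorem, after a linear change of coordinates in $\C^3$, the set $\Lambda(\cS_z)$ lies in the unit ball and $\sum t_jw_jw_j^*=I$ for some $t_j>0$ and unit vectors $w_j=\Lambda\psi_j$. Take $F=\Theta(\sum t_j\psi_j\bar w_j/\sqrt3)$. Then $\sum\Lambda_i(F)\otimes\Theta_i=\sum\Theta_i\otimes\Theta_i/\sqrt3$ has the eigenvalue $2/\sqrt3$. The same expression for $\mathsf B\Psi\mathsf C$ has norm at most $1$. Hence
\begin{equation}\label{gap}
\Big\|\sum\Lambda_i(F')\otimes\Theta_i\Big\|\ge2/\sqrt3-1>0.15 .
\end{equation}
As $F'$ has no linear terms, $d\le2$.

Choose $\phi_1,\phi_2\in\cS_z$ with Jacobian of largest modulus at $z$, and use $t=\Phi=(\phi_1,\phi_2)$ as coordinates. Let $a_\alpha$ be the largest modulus of the coefficient of $t^\alpha$ in a member of $\cS_z$. Then $a_\alpha\le1$ for $|\alpha|=1$. If $|\alpha|\ge2$ and $a_\alpha>0$, let $\Lambda$ consist of the coefficients of $t_1,t_2,t^\alpha$. Removing the linear part of a member of $\cS_z$ leaves a member of $3\cS_z$. So the third basis vector has length at most $3/a_\alpha$ in John's coordinates, and \eqref{gap} gives $a_\alpha\le20\|F'_\alpha\|$. Thus $m=\sum a_\alpha t^\alpha$ is majorized, coefficient by coefficient, by $t_1+t_2+20m^2/(1-m)$. By the method of majorants, $m$ converges on $r\D^2$ for an absolute constant $r>0$.

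Summing Taylor series at $t\in r\D^2$ gives a character of $R(X)$, that is, a point $h(t)\in X$. The map $h$ is holomorphic. If $f_n\to\phi_j$ with $\|f_n\|\le1$, then $f_n\circ h\to t_j$ by Vitali's theorem. So $h$ is injective, hence open, and its range lies in $\Omega$. A path from $z$ of length less than $r/2$ stays in $h(\frac r2\D^2)$. Since $r$ does not depend on $z$, the second assertion follows. The third follows from it by the Schwarz lemma.
\end{proof}

A \emph{contact point} of $Q\in\cQ$ is a $u\in B$ with $Q(u)=1$. A \emph{contact function} is a $\psi\in\cS_z$ whose differential is a contact point. We call $Q$ \emph{full} if it is positive definite and has two linearly independent contact points $u_1,u_2$. We then choose contact functions with $d\phi_j=u_j$, and write $\Phi=(\phi_1,\phi_2)$ and $\delta=1-Q$.

\begin{lem}\label{curve}
Let $Q$ be full, and let $v$ be a vector with $|u(v)|=1$ for all contact points $u$. Put $\gamma(\zeta)=\Phi^{-1}(\zeta\,d\Phi(v))$ for small $\zeta$. Then $\psi(\gamma(\zeta))=\zeta\,d\psi(v)$ for every contact function $\psi$.
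\end{lem}

\begin{proof}
Write $d\psi=au_1+bu_2$. A unitary matrix carries $(\phi_1,\phi_2,\psi)/\sqrt3$ to $(g_1,g_2,\rho)$, where
$$\rho=(\psi-a\phi_1-b\phi_2)/\sqrt{3(1+|a|^2+|b|^2)}.$$
Then $Q(dg_1)+Q(dg_2)=1$, and the basis $w_1,w_2$ dual to $dg_1,dg_2$ is bounded independently of $\psi$. Apply \eqref{real} to $F=\Theta(g_1,g_2,\rho)$. Put $x_j=\mathsf Ce_j$, $y_j=\mathsf B^*e_j$ and $U=d\Psi$.

We have $\langle U(w)x_3,y_i\rangle=dg_i(w)$ for $i=1,2$. Sum Bessel's inequality over two vectors $w$ with $\sum Q_w=Q$. This gives
$$1=Q(dg_1)+Q(dg_2)\le\int Q(d\psi')\,d\langle E(\psi')x_3,x_3\rangle\le1 .$$
So $x_3$ lies in the spectral subspace $H_0$ of the contact functions, and $y_i=U(w_i)x_3$. In the same way $y_3\in H_0$ and $x_j=-U(w_j)^*y_3$. It follows that $\langle\Psi x_j,y_i\rangle$ is symmetric in $i,j\in\{1,2\}$. Therefore
$$2\rho=\sigma(w_2,w_1)-\sigma(w_1,w_2),\qquad \sigma(w,w')=\langle\mathsf G\Psi U(w')^*y_3,\Psi^*U(w)x_3\rangle .$$
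Evaluate at $\gamma(\zeta)$ and replace the two displayed factors $\Psi$ by $\zeta U(v)$. The operator $U(v)$ is unitary on $H_0$, and $\mathsf Gy_3=\mathsf G^*x_3=0$. So the modified form vanishes when either argument is $v$, and its alternating part is zero.

Let $\Delta(\zeta)$ be the supremum of $|\psi(\gamma(\zeta))-\zeta\,d\psi(v)|$ over all contact functions. The replacement changes $\sigma$ by $O(|\zeta|\Delta(\zeta))$. Hence $\Delta(\zeta)\le C|\zeta|\Delta(\zeta)$, and $\Delta=0$ near $0$.
\end{proof}

\subsection{Extremal measures}
The next lemma says that a third direction cannot be added to the cotangent space, even with the help of an auxiliary representation.

\begin{lem}\label{third}
Let $Q$ be full. Let $\pi$ be a contractive representation of $R(X)$ on a Hilbert space $M$, and suppose that
$$f\mapsto\begin{pmatrix}0&q(f)&\lambda(f)\\0&\pi(f)&p(f)\\0&0&0\end{pmatrix}$$
is a bounded homomorphism of $\fm$ into the operators on $\C\oplus M\oplus\C$. Suppose that on the unit ball of $\fm$,
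\begin{equation}\label{defect}
pp^*\le C\delta(df)(I-\pi\pi^*),\qquad q^*q\le C\delta(df)(I-\pi^*\pi),
\end{equation}
and $\lambda(f)\to0$ as $\delta(df)\to0$. Then $\lambda=0$.
\end{lem}

\begin{proof}
Use $Q$-orthonormal coordinates on covectors. For small $\eps>0$, let $\eta$ be the supremum of $\eps^2|\lambda|^2-\delta/2$ on the unit ball of $\fm$. Then $0\le\eta=o(\eps^2)$. With $r=1-\eta$, the formula
$$T(f)=\begin{pmatrix}0&r\sqrt\eps\,q\otimes\Theta_3&r\,\Theta(df,\eps\lambda)\\0&\pi\otimes I&\sqrt\eps\,p\otimes I\\0&0&0\end{pmatrix}$$
defines a homomorphism. By \eqref{defect} and Parrott's completion formula \cite{Par78}, $T(f)$ is a contraction if its upper right entry has norm at most $1-2C\eps\delta$. That norm is at most $r(1-\delta/2+\eps^2|\lambda|^2/2)\le1-\delta/4$. So $T$ extends to a contractive, and hence completely contractive, representation of $R(X)$.

Let $f\in\fm$ with $\|f\|\le1$ and $df=0$. Apply $T$ to $\Theta(f_1,f_2,tf)$, where $t>0$ and the $f_j$ lie in the unit ball of $\fm$ with $df_j\to u_j$. In the limit, the upper right entry gives
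$$r\,\|R+t\eps\lambda(f)\,\Theta_3\otimes\Theta_3\|\le\sqrt{2+t^2},\qquad R=\sum_{j=1}^2\Theta_j\otimes\Theta(u_j,0).$$
Let $Z=e_1\otimes u_1+e_2\otimes u_2$ and $|\omega|=1$. The unit vectors
$$x=e_3\otimes e_3/\sqrt2+\omega\bar Z/2,\qquad y=Z/2+\omega\, e_3\otimes e_3/\sqrt2$$
satisfy $Rx=\sqrt2\,y$ and $\langle(\Theta_3\otimes\Theta_3)x,y\rangle=\frac\omega2\overline{\det(u_1,u_2)}$. Hence
$$r\big(\sqrt2+\tfrac12t\eps|\lambda(f)\det(u_1,u_2)|\big)\le\sqrt{2+t^2}.$$
Put $t=\tau\eps$, and let first $\eps\to0$ and then $\tau\to0$. We get $\lambda(f)=0$. So $\lambda$ is a linear function of $df$, and it vanishes at $u_1$ and $u_2$.
\end{proof}

Let $Q'$ be a full form, or a form $Q_v$ with $\|v\|=1$. In \eqref{parrott}, let $A(u)$ be the column of $Q'$-orthonormal coordinates of $u$. Take a normal dilation, and let $\mu$ be the spectral measure of the unit vector on which $A$ acts. It is a representing measure for $z$. If $u$ is a contact point and $df_n\to u$ with $f_n$ in the unit ball of $\fm$, then $f_n$ converges in $L^2(\mu)$ to the vector $A(u)$. We thus obtain a linear map $u\mapsto\hat u$ onto a subspace $\mathcal E$ of the closure $H^2_0$ of $\fm$ in $L^2(\mu)$, with
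\begin{equation}\label{mu}
\|\hat u\|^2=Q'(u),\qquad P_{\mathcal E}f=\widehat{df}\ \ (f\in\fm),\qquad |\hat u|=1\text{ for contact points }u.
\end{equation}

\begin{lem}\label{local}
{\rm(a)} Suppose $Q$ is full and all its contact points are multiples of $u_1$ or $u_2$. Then, with $Q'=Q$,
$$\int fg\,\overline{\hat u_1\hat u_2}\,d\mu=\int\widehat{df}\,\widehat{dg}\,\overline{\hat u_1\hat u_2}\,d\mu\qquad(f,g\in\fm).$$
{\rm(b)} If $\|v\|=\|v'\|=1$ and $Q=\frac12(Q_v+Q_{v'})$ is full, then $v$ is tangent to a geodesic.
\end{lem}

\begin{proof}
In case (a), put $k=\hat u_1\hat u_2$. Let $\ell$ be the combination of second derivatives at $z$, in the coordinates $\Phi$, for which $\ell(fg)$ is the right hand side above.

In case (b), take $Q'=Q_v$ and $\phi=\hat u$, where $u(v)=1$. Let $f_j$ be the Taylor coefficients of $f\circ\gamma$, with $\gamma$ as in Lemma \ref{curve}. We claim that $\langle f,\phi^j\rangle=f_j$ for all $j\ge0$. Then $\sum f_j\zeta^j$ is the Poisson integral $\int f\,(1-|\zeta|^2)|\phi-\zeta|^{-2}d\mu$, so $\gamma$ extends to a disk in $X$. By Lemma \ref{complete} it is a geodesic. The claim is clear for $j\le1$. Assume it for $j<n$, and put $k=\phi^n$ and $\ell(f)=f_n$.

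In both cases we must show that $\lambda(f)=\langle f,k\rangle-\ell(f)$ vanishes on $\fm$. Let $J$ be the closed span of $R(X)\mathcal E$ and let $M=H^2_0\ominus J$. Define $\pi$ by compressing multiplication to $M$, and put $p(f)=P_Mf$ and $q(f)m=\langle fm,k\rangle$. For $f\in\fm$, write $e=\widehat{df}$. Testing against $R(X)\mathcal E$ shows that
$$P_J(\bar fk)=\bar ek\ \text{ in (a)},\qquad P_J(\bar fk)=\sum_{j=1}^{n-1}\bar f_j\phi^{n-j}\ \text{ in (b)}.$$
Hence $\langle fP_Jg,k\rangle=\ell(fg)$, that is, $\lambda(fg)=q(f)p(g)$. Also $p(fg)=\pi(f)p(g)$. Since $p(\fm)$ is dense in $M$, it follows that $q(fg)=q(f)\pi(g)$. So we have a homomorphism as in Lemma \ref{third}.

Let $\|f\|\le1$, $\Delta=(1-|f|^2)^{1/2}$ and $m\in M$. As $e$ and $\bar ek$ lie in $J$,
\begin{align*}
\langle f,m\rangle&=\langle1-\bar fe,\bar fm\rangle-\langle\Delta e,\Delta m\rangle,\\
\langle fm,k\rangle&=\langle fm,(1-f\bar e)k\rangle-\langle\Delta m,\Delta\bar ek\rangle .
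\end{align*}
Here $1-\bar fe$ is orthogonal to $M$ because $\fm H_0^2\perp\mathcal E$, and $(1-f\bar e)k\in J$. Moreover,
$$\|1-\bar fe\|^2+\|\Delta e\|^2=1-\|e\|^2\le2\delta(df).$$
We also have $\|P_{M^\perp}fm\|^2+\|\Delta m\|^2=\|m\|^2-\|\pi(f)m\|^2$, and the same with $\bar f$ and $\pi(f)^*$. The Cauchy--Schwarz inequality now gives \eqref{defect}.

Finally, let $\delta(df)\to0$. Along a subsequence, $f$ tends on $\Omega$ to a contact function $\psi$, and in $L^2(\mu)$ to an element of $\mathcal E$. The space $\mathcal E$ is orthogonal to $k$. Also $\ell(\psi)=0$ by Lemma \ref{curve}, which in case (a) applies to every $v$ with $|u_1(v)|=|u_2(v)|=1$. So $\lambda(f)\to0$, and Lemma \ref{third} applies.
\end{proof}

\subsection{Decomposition of forms}
Let $Q$ be full. Choose $Q$-orthonormal coordinates $u=(x,y)$ with $u_1=(1,0)$. Let $\Lambda_1$ be the set of limit points of $y/\sqrt{1-x^2}$ as $(x,y)\in B$ and $x\uparrow1$. We shall use the following observation twice.

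\smallskip
\noindent$(*)$ Let $|g_n|\le1$ on a probability space, with $\int g_n=x_n\uparrow1$. Then a subsequence of $(g_n-1)/\sqrt{1-x_n^2}$ converges weakly in $L^2$ to $i\theta$, where $\theta$ is real and $\|\theta\|\le1$.
\smallskip

Indeed, $\|g_n-1\|_2^2\le2(1-x_n)$ and $\|\re(g_n-1)\|_1=1-x_n$.

\begin{lem}\label{line}
The set $\Lambda_1$ lies in a real line through $0$.
\end{lem}

\begin{proof}
Let $l$ be the largest modulus in $\Lambda_1$. We may assume $l\in\Lambda_1$. Take $l'>l$, $0<a<1$ and $\alpha=\sqrt{1-a^2}/l'$. The matrix
$$A(u)=\begin{pmatrix}x&\alpha y\\0&ax\end{pmatrix}$$
is a contraction when $\alpha^2|y|^2\le(1-|x|^2)(1-a^2|x|^2)$. For $|x|$ near $1$, this holds on $B$ for every $a$, by the choice of $l'$. On the rest of $B$ it holds once $a$ is near $1$.

Dilate \eqref{parrott}. By taking weak limits in the commutative von Neumann algebra of the dilation, we find contractions $N_u$, $u\in B$, with $\langle N_uh_j,k_i\rangle=A(u)_{ij}$. Here $h_1,h_2,k_1,k_2$ are orthonormal. For $N=N_{u_1}$, we have $Nh_1=k_1$ and $N^*k_1=h_1$. So $g=N_uN^*$ satisfies
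$$\langle gh_1,h_1\rangle=x,\quad\langle h_2,(g^*-1)h_1\rangle=\alpha y,\quad\langle N^*k_2,(g-1)h_1\rangle=0 .$$
Apply $(*)$ to the spectral measure of $h_1$. Every $s\in\Lambda_1$ then has the form
$$s=\alpha^{-1}\langle aN^*k_2-h_2,i\theta h_1\rangle .$$
Since $\|aN^*k_2-h_2\|^2\le1-a^2$, this says that $s=\int e\theta$ for one fixed $e\in L^2$ with $\|e\|\le l'$. Taking $s=l$ gives $\|\re e\|\ge l$. Hence $|\im s|^2\le l'^2-l^2$ on $\Lambda_1$. Let $l'\downarrow l$.
\end{proof}

Hermitian forms on vectors are paired with those on covectors by $\langle|u|^2,Q\rangle=Q(u)$. We write $|Q|$ for the Hilbert--Schmidt norm. Suppose a smooth function attains its maximum on $\cQ$ at a positive definite $Q$. By Lagrange's principle, its gradient is a non-negative combination of forms $|u|^2$ with $u$ a contact point. If the gradient is positive definite, $Q$ is therefore full.

\begin{proof}[Proof of part (1)]
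Suppose the assertion fails. Then some positive definite $W$ has a larger maximum on $\cQ$ than on $\cQ'=\operatorname{conv}\{Q_v:\|v\|\le1\}$. For small $\eps$, a maximizer $Q$ of $\langle W,Q\rangle+\eps|Q|^2$ on $\cQ$ is not in $\cQ'$. So it is positive definite, and it is full. Take $\mu$ as in \eqref{mu} and put $c=\hat u_2/\hat u_1$.

Suppose first that $c$ takes only two values, on sets $A_1$ and $A_2$. Then $\hat u=u(v_j)\hat u_1$ on $A_j$ for suitable vectors $v_j$. By \eqref{mu}, $df(v_j)$ is the average of $f/\hat u_1$ over $A_j$, so $\|v_j\|\le1$. Then $Q=\sum\mu(A_j)Q_{v_j}\in\cQ'$, a contradiction.

Thus $1,c,\bar c$ are linearly independent. By \eqref{mu}, $\||\hat u|^2-1\|_1\le3\sqrt{\delta(u)}$ on $B$. Writing $u=au_1+bu_2$, we obtain
\begin{equation}\label{growth}
|ab|\le C\sqrt{\delta(u)}\qquad(u\in B).
\end{equation}
In particular, Lemma \ref{local}(a) applies. Let $q=\int c\,d\mu$. The limits of $(u-u_1)/\sqrt{1-x^2}$ that define $\Lambda_1$ have the form $s_1(u_2-qu_1)$. The corresponding limits at $u_2$ have the form $s_2(u_1-\bar qu_2)$.

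The identity of Lemma \ref{local}(a) extends to weak-$*$ limits of $f$ and $g$ in $L^\infty(\mu)$. Apply it to the difference quotients at $u_1$ and at $u_2$, and pass to the limit in each in turn by $(*)$. We get
$$-\int\theta_1\theta_2\,d\mu=s_1s_2\int|c-q|^2d\mu .$$
So $s_1s_2$ is always real. With Lemma \ref{line}, this puts all the numbers $s_1$ and $\bar s_2$ on one real line through $0$. Choose $\omega\in\T$ that makes them purely imaginary, and put $H(u)=\re(\omega\bar ab)$. By \eqref{growth}, $1-x^2=O(\delta)$ near $u_1$, and similarly near $u_2$. Hence $H=o(\sqrt\delta)$ on $B$ as $\delta\to0$. It follows that
$$(1-o(t^2))(Q\pm tH)\in\cQ\qquad(t\to0).$$
The function we maximized has, at these two points, an average value exceeding its value at $Q$ by $\eps t^2|H|^2-o(t^2)$. This is a contradiction.
\end{proof}

A full form is equal to any convex combination of forms $Q_v$ that dominates it, since the difference vanishes at $u_1$ and $u_2$. By Lemma \ref{local}(b), we conclude:

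\smallskip
\noindent(A) Every full form is a convex combination of forms $Q_v$, where each $v$ is tangent to a geodesic and $|u(v)|=1$ for all contact points $u$.

\begin{proof}[Proof of part (2)]
Let $u_1(v)=u_2(v)=1$. If there is a unit vector $v'\notin\C v$ with $|u_1(v')|=|u_2(v')|=1$, use Lemma \ref{local}(b). Otherwise, maximize $Q(u_1)+Q(u_2)+\eps\log\det Q$ on $\cQ$. The maximizer is full. Applying (A) and letting $\eps\to0$, we see that $v$ is a limit of vectors tangent to geodesics. Montel's theorem and Lemma \ref{complete} finish the proof.
\end{proof}

We also record the dual form of part (1), which follows from the bipolar theorem.

\smallskip
\noindent(B) If $W$ is a positive definite form on vectors, then $W\le\sum t_i|w_i|^2$ with $w_i\in B$, $t_i>0$ and $\sum t_i=\max_{\|v\|=1}W(v)$. In particular, $|w_i(v)|=1$ at every maximizer $v$.
\smallskip

In (A) and (B), five terms suffice by Carath\'eodory's theorem.

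\section{Variations of geodesics}

A function $\psi\in\cS$ is \emph{extremal} on a geodesic $\gamma$ if $\psi\circ\gamma$ is an automorphism of $\D$. By the Schwarz--Pick lemma, this can be tested on one tangent vector or on one pair of points. The \emph{face} of a unit vector $v$ at $z$ is $\{u\in B_z:u(v)=1\}$. It is a compact convex subset of a complex line, and we call it \emph{thick} if it has interior there. The faces of a geodesic are those of its unit tangent vectors.

Let $\gamma$ have left inverses $\phi_1,\phi_2$ whose differentials $u_1,u_2$ at $z=\gamma(0)$ are independent, and let $\Phi=(\phi_1,\phi_2)$. For each left inverse $\psi$, write
$$d\psi=d\phi_1+n_\psi\,d(\phi_2-\phi_1)\quad\text{along }\gamma.$$
Where $d\Phi$ is invertible, this identifies the face at $\gamma(\zeta)$ with the set of all $n_\psi(\zeta)$.

A geodesic on which $\phi_1$ and $\phi_2$ are extremal is mapped by $\Phi$ to the graph of an automorphism of $\D$. We call it a \emph{lift} of that graph. A lift through a point where $d\Phi$ is invertible is unique, and such lifts vary continuously by Montel's theorem and Lemma \ref{complete}. A number $c\in\T\setminus\{1\}$ is a \emph{partner} of $\gamma$ at $\zeta$ if the graph of the rotation about $\zeta$ with multiplier $c$ has a lift through $\gamma(\zeta)$. Define $v_c$ by $u_1(v_c)=1$ and $u_2(v_c)=c$. By the Geodesic Theorem, $c$ is a partner at $0$ if and only if $\|v_c\|=1$.

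\subsection{Infinitesimal variations}
A \emph{generator} is a vector field $a-\bar a\zeta^2-\zeta h(\zeta)$ on $\D$ with $h$ holomorphic and $\re h\ge0$, as in \cite{BP}. It is \emph{real} if its negative is also a generator, that is, if $h$ is an imaginary constant. The real generators form the Lie algebra of $\operatorname{Aut}\D$. A generator whose $1$-jet at $0$ vanishes is zero.

Suppose $f_k:\D\to\D$ are holomorphic and the $1$-jet of $f_k-\id$ at $0$ is $O(\sigma_k)$, where $\sigma_k\downarrow0$. The Schwarz lemma and Harnack's inequality show that a subsequence of $(f_k-\id)/\sigma_k$ converges to a generator.

\begin{lem}\label{variation}
Let $\gamma_k\to\gamma$ be geodesics whose $1$-jets at $0$ differ from that of $\gamma$ by $O(\sigma_k)$. Then a subsequence of $(\gamma_k-\gamma)/\sigma_k$ has a limit $\dot\gamma$. For each left inverse $\psi$ of $\gamma$, the field $d\psi(\dot\gamma)$ is a generator. It is real if $\psi$ is a limit of left inverses $\psi_k$ of the $\gamma_k$.
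\end{lem}

\begin{proof}
We have $\Phi\circ\gamma_k-\Phi\circ\gamma=O(\sigma_k)$ locally uniformly. So $\gamma_k-\gamma=O(\sigma_k)$ off a discrete set, and hence everywhere by the maximum principle. Now consider the self-maps $\psi\circ\gamma_k$ and $\psi_k\circ\gamma$.
\end{proof}

We call $\dot\gamma$ a \emph{variation}, and $Y=d(\phi_2-\phi_1)(\dot\gamma)$ its \emph{normal part}. Thus $d\psi(\dot\gamma)=d\phi_1(\dot\gamma)+n_\psi Y$. Unless stated otherwise, $\sigma_k$ is the distance between the $1$-jets, so that $\dot\gamma$ has a nonzero $1$-jet.

\begin{lem}\label{affine}
Suppose the face of $\gamma$ at $0$ is thick. Suppose there is a family of variations such that all $d\psi(\dot\gamma)$ are real and the values $Y(0)$ span $\C$ over $\mathbb R$. Then the fields $Y$ have a common zero on $\T$, and $d\Phi$ is invertible along $\gamma$. If $\D$ is identified with the upper half-plane $\HH$ so that this zero is $\infty$, then
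$$n_\psi(\zeta)=k_1+k_2\zeta,\qquad k=k(\psi)\in\mathbb R^2.$$
\end{lem}

\begin{proof}
All the fields $n_\psi Y$ are real generators. So $n_\psi$ is rational and real on $\T$. Some $n_\psi$ is non-real at $0$, and therefore has a pole on the Riemann sphere. This pole is a common zero of the quadratic fields $Y$. They have at most one common zero, so by symmetry it lies on $\T$. In $\HH$, the fields $Y$ then span the real polynomials of degree at most $1$. These have no common zero in $\HH$, which gives the invertibility. Finally, $n_\psi$ and $\zeta n_\psi$ are real polynomials of degree at most $2$.
\end{proof}

We then call $\gamma$ \emph{affine}. Its faces are linear images of one convex set $\{k(\psi)\}\subset\mathbb R^2$. As $\zeta$ varies, every Euclidean structure on $\mathbb R^2$ occurs up to scale.

\begin{lem}\label{rotation}
Let $N$ be a holomorphic map from a neighbourhood of $0$ into $\HH$, and let $m_\xi$ be the rotation about $\xi$ through the angle $2\arg N(\xi)$. Consider the plane of real generators $m_0^{-1}\partial m_\xi|_{\xi=0}$. Its nonzero members are all hyperbolic if $|N'(0)|<2\im N(0)$. It has an elliptic member if $|N'(0)|>2\im N(0)$. If $N$ is a M\"obius map of $\D$ onto $\HH$, the graphs of all the $m_\xi$ pass through one point of $\T^2$.
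\end{lem}

\begin{proof}
The generator in the direction $w$ is $A-\bar A\zeta^2+2i\zeta\im(wN'(0)/N(0))$, where $A=(\overline{N(0)}/N(0)-1)w$. Its discriminant gives the first two assertions. For the last one, pass to a half-plane coordinate in which $N$ is a real multiple of $(\xi-b)/(\xi-a)$ with $a,b$ real. The equation of the graph is
$$\frac{y-\xi}{y-\bar\xi}=\frac{N}{\bar N}\cdot\frac{x-\xi}{x-\bar\xi},$$
and $(x,y)=(a,b)$ satisfies it.
\end{proof}

\subsection{Persistence}
The next two lemmas show that a pair of extremal functions stays extremal at nearby points. Note that the graphs through a fixed point of $\T^2$ foliate $\D^2$.

\begin{lem}\label{one}
Suppose that all $n_\psi$ are constants in $[0,1]$, and that $\gamma$ has exactly one partner at $0$. Then $d\Phi$ is invertible along $\gamma$, and $\gamma$ has exactly one partner at every point. The corresponding graphs pass through one point of $\T^2$. In particular, their lifts fill a neighbourhood of each point of $\gamma$.
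\end{lem}

\begin{proof}
\textbf{1. Barriers.} Call a holomorphic function $N$ on $\D$ a \emph{barrier} if $\im N$ does not change sign and $\re N(\zeta)(c-1)\le0$ for every partner $c$ at every $\zeta$. In this step we do not use the hypothesis on partners at $0$. Let $\omega\in\T$ satisfy $\re\omega(c-1)<0$ for all partners $c$ at $0$. We prove the following.

\emph{For every $c_*\in\T$ with $\re\omega(c_*-1)>0$, there is a barrier with $|N(0)|=1$ and $\re N(0)(c_*-1)\ge0$. The sign of $\im N$ can be taken independent of $c_*$.}

Let $v^\eps$ be a unit vector maximizing
$$W_\eps=\tfrac12(|u_1|^2+|u_2|^2)+\eps\re\big(\omega(u_2-u_1)\bar u_1\big),$$
with $u_1(v^\eps)>0$. Since $W_\eps(v_1)=1$, the second term is non-negative at $v^\eps$. The condition on $\omega$ then gives $v^\eps\to v_1$, and the maximum is $1+o(\eps)$. Take $w_i$ as in (B), with $w_i(v^\eps)=1$. Evaluating at $v_{c_*}$ shows that one of them, say $w$, has $|w(v_{c_*})|>1$. The face of $v_1$ is $[u_1,u_2]$. So $v^\eps\ne v_1$, and along a subsequence $w$ tends to $u_1$ or to $u_2$. Assume first that $w\to u_1$.

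The $w_i$ have at least two distinct limits. So $v^\eps$ is tangent to a geodesic $\tilde\gamma$, and by Lemma \ref{variation} the fields $d\phi_1(\dot\gamma)$ and $Y$ are real. Both vanish at $0$. Our normalization gives $d\phi_1(\dot\gamma)=0$, so $Y$ is a nonzero real multiple of $i\zeta$. This shows that $d\Phi$ is invertible along $\gamma$, and that
$$(\phi_2-\phi_1)\circ\tilde\gamma=i\sigma\zeta(1+o(1)),\qquad\sigma\in\mathbb R\setminus\{0\},\quad\sigma\to0 .$$
We fix the sign of $\sigma$ along a subsequence chosen independently of $c_*$.

Let $\psi$ be a left inverse of $\tilde\gamma$ with $d\psi=w$. Write $\phi_1\circ\tilde\gamma=\zeta(1-h_1)$ and $\psi\circ\gamma=\zeta(1-h_2)$. Then $\re h_j\ge0$ and $h_1(0)\ge0$. Put $h=h_1+h_2$ and $\tau=|h(0)|$, so that $h_j=O(\tau)$ locally uniformly. Write $w=(1-h_2(0))(u_1+n(u_2-u_1))$. Then $n\ne0$ and $n\to0$. The equation $w(v^\eps)=1$ gives $n=h(0)(1+o(1))/(i\sigma)$. Thus $0<\tau=o(\sigma)$.

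Let $N$ be a limit of $h/(i\tau\operatorname{sgn}\sigma)$. The inequality $|w(v_{c_*})|>1$ gives $\re N(0)(c_*-1)\ge0$. The inequality $|w(v_c)|\le1$ gives the barrier condition at $0$.

Now let $c$ be a partner at $\zeta\ne0$. Its lift meets $\tilde\gamma$ at a point $\tilde\gamma(\xi)$ with $\xi\to\zeta$, and
$$s:=\phi_1(\tilde\gamma(\xi))-\zeta=i\sigma\zeta(1+o(1))/(c-1).$$
Apply the Schwarz--Pick lemma to $\psi$ on that lift, at the points $\gamma(\zeta)$ and $\tilde\gamma(\xi)$. Since $\xi-\psi(\gamma(\zeta))=s+\zeta h(\zeta)+o(\tau)$, we get
$$|s+\zeta h(\zeta)+o(\tau)|\le|s|(1+O(\tau)).$$
In the limit, $\re N(\zeta)(c-1)\le0$.

If $w\to u_2$, interchange $\phi_1$ and $\phi_2$ and take the reciprocal of the resulting function. The interchange replaces $c$ by $\bar c$ and reverses the sign of $\sigma$, so the same half-plane is obtained.

\textbf{2. The angle of the partner.} Suppose there is no partner at some point. Apply Step 1 there with $\omega=-1$. Let $c_*\to1$ from above if $\im N\ge0$, and from below otherwise. The values of the barriers at that point tend to $-1$. By Harnack's inequality the constant $-1$ is a barrier. This excludes partners everywhere, contrary to the hypothesis.

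Let $e^{i\beta_0}$, $0<\beta_0<2\pi$, be the partner at $0$. Apply Step 1 at $0$ with $c_*$ tending to $e^{i\beta_0}$ from either side. In the limit we get barriers $N_+$ and $N_-$, with values in $\HH$ and $-\HH$, such that $\arg N_+(0)=\pi-\beta_0/2$ and $\arg N_-(0)=-\beta_0/2$. Every partner $e^{i\beta}$ at $\zeta$ satisfies
$$-2\arg N_-(\zeta)\le\beta\le2\pi-2\arg N_+(\zeta).$$
The two bounds are harmonic and agree at $0$, so they agree everywhere. Thus the partner is unique, and its angle is $2\arg N$ with $N=1/N_-:\D\to\HH$.

\textbf{3. The common point.} By Lemma \ref{rotation}, it remains to show that $N$ is a M\"obius map onto $\HH$. If not, the nonzero generators in that lemma are hyperbolic. So $(\xi,t)\mapsto m_\xi\exp(tZ)$ is a local diffeomorphism at $(0,0)$, uniformly for $Z$ in the compact set of elliptic or parabolic generators of norm one.

Let $m\ne m_0$ be a rotation about $0$ close to $m_0$. Taking for $Z$ the generator of rotations about $x$, we find a small continuous function $\xi(x)$ on $\D$ with $\xi(0)=0$ and $m_{\xi(x)}(x)=m(x)$. Let $\gamma_\xi$ be the lift of $m_\xi$. The map $(\xi,x)\mapsto(x,m_\xi(x))$ is a local diffeomorphism. By invariance of domain, $\Phi$ is locally biholomorphic along the $\gamma_\xi$. Hence $\gamma_{\xi(x)}(x)$ is holomorphic in $x$ and is a lift of $m$ through $z$. This is a second partner at $0$, a contradiction.
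\end{proof}

\begin{defn}
The pair $\phi_1,\phi_2$ is \emph{persistent} for $\gamma$ at $z$ if through every $w$ near $z$ there is a geodesic on which both are extremal, and these geodesics tend to $\gamma$ as $w\to z$. Its \emph{chord} is the segment $[u_1,u_2]$ in the face.
\end{defn}

\begin{lem}\label{two}
If $\gamma$ has two partners at $0$, then $\phi_1,\phi_2$ is persistent at $z$.
\end{lem}

\begin{proof}
Let $c_0=1$, let $c_1,c_2$ be the partners, and let $\gamma_0=\gamma,\gamma_1,\gamma_2$ be the lifts. Put $Q^0=\sum p_iQ_{v_{c_i}}$, with $p_i>0$ and $\sum p_i=1$. Its contact points are multiples of $u_1$ or $u_2$. Let $z_k\to z$, and let $Q_k$ maximize $Q(u_1)+Q(u_2)-|Q-Q^0|^2$ on $\cQ_{z_k}$. Since $B_w$ depends continuously on $w$, we have $Q_k\to Q^0$. By Lagrange's principle, $Q_k$ is full and has contact points tending to $u_1$ and to $u_2$.

Decompose $Q_k$ by (A). Along a subsequence, the directions tend to vectors $v_c$. These numbers $c$, with the limiting weights, have mean $\sum p_ic_i$. We show that $\phi_1$, and by symmetry $\phi_2$, is extremal on each of the geodesics $\tilde\gamma$ in the decomposition when $k$ is large. Taking $p_0$ close to $1$ then proves the lemma.

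Let $\psi$ be a contact function of $Q_k$ with differential near $u_1$. Normalize it by an automorphism so that $\psi(z)=0$ and $d\psi(v_1)>0$. Put $R=\psi-\phi_1$ and $s=|dR(z)|$, so that $s\to0$. The Schwarz lemma and Harnack's inequality give
$$\re dR(v_{c_i})\le0,\qquad R(\gamma_i(\zeta))=\zeta\,dR(v_{c_i})+O(s|\zeta|^2).$$
Each $\tilde\gamma$ is uniformly transversal to two of the $\gamma_i$. It meets them at points $P,P'\to z$ whose distances from $z$ are $O(|P-P'|)$. In the coordinates $\Phi$ the $\gamma_i$ are straight lines, so
$$\frac{R(P)-R(P')}{\phi_1(P)-\phi_1(P')}=dR(v_c)+o(s).$$
If $\tilde\gamma$ passes through $z$, read the quotient as a derivative. As $\psi$ is extremal on $\tilde\gamma$, the hyperbolic distance between $\phi_1(P)$ and $\phi_1(P')$ is at most that between $\psi(P)$ and $\psi(P')$. Hence $\re dR(v_c)\ge-o(s)$.

The function $\re dR(v_c)$ is affine in $c$. Averaging gives $\re dR(v_{c_i})=o(s)$ for $i=0,1,2$. Together with $\im dR(v_1)=0$, this forces $dR=o(s)$. So $s=0$ for large $k$. Then $R$ vanishes on the $\gamma_i$, the two hyperbolic distances are equal, and $\phi_1$ is extremal on $\tilde\gamma$.
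\end{proof}

\begin{lem}\label{separate}
Let $v_k',v_k''$ be unit vectors at $z_k\to z$, both tending to $v$. Let $K'$ and $K''$ be nonempty sets of limits of points of their faces. If no line weakly separates $K'$ from $K''$ in $\{u:u(v)=1\}$, then $v_k'$ and $v_k''$ are proportional for large $k$.
\end{lem}

\begin{proof}
Otherwise, normalized differences $Q_{v_k'}-Q_{v_k''}$ have a nonzero limit tangent to the manifold of rank one forms. It has the form $\re(u(h)\overline{u(v)})$. On $\{u(v)=1\}$ this is a nonzero real affine function, non-negative on $K'$ and non-positive on $K''$.
\end{proof}

\section{Proof of the Classification Theorem}

\subsection{Thick faces}
Let $K$ be a thick face of a vector $v$, with a complex affine coordinate $n$. By the Geodesic Theorem, $v$ is tangent to a geodesic $\gamma$. For $p\in K$, let $V(p)$ be the maximum of $\int|n|^2d\nu$ over probability measures on $K$ with mean $p$. Then $V$ is the least concave majorant of $|n|^2$. It is affine exactly when the extreme points of $K$ lie on a circle, and we then call $K$ \emph{round}.

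An affine function $A$ supporting $V$ at an interior point $p$ defines a \emph{supporting disk} $\{|n|^2\le A(n)\}$. This disk contains $K$, and its boundary carries every maximizing measure at $p$. Every disk has the form $\{|u(v')|\le1\}$ for some vector $v'$. We call it \emph{tight} if $\|v'\|=1$.

\begin{lem}\label{disks}
At each interior point $p$ of $K$ there is a tight supporting disk. If $V$ is not differentiable at $p$, there are at least two.
\end{lem}

\begin{proof}
Let $\nu$ be maximizing at $p$, and let $u_0\ne0$ satisfy $u_0(v)=0$. Let the unit vector $v^\eps$ maximize $W_\eps=\int|u|^2d\nu+\eps|u_0|^2$, and let $v'$ be a limit as $\eps\to0$. Then $|u(v')|=1$ on the support of $\nu$. If $v'\notin\C v$, it defines the required disk.

Suppose instead that $v^\eps\to v$. Take $W_\eps\le\sum t_i|w_i|^2$ as in (B), with $w_i(v^\eps)=1$. Equality holds at $v^\eps$, so $\sum t_iw_i=W_\eps(\cdot,v^\eps)\to p$. By Lemma \ref{separate}, we may take $v^\eps=v$ for small $\eps$. Then $\sum t_i\delta_{w_i}$ is a probability measure on $K$ with mean $p$ and a larger second moment than $\nu$. This is impossible.

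If $V$ is not differentiable at $p$, its gradients at nearby points have at least two limits. This gives the second assertion.
\end{proof}

\begin{lem}\label{cross}
Let $I$ be an open segment in the interior of $K$ on which $V$ is not affine. Then $\gamma$ has a persistent pair whose chord joins two extreme points of $K$ and crosses $I$ transversally.
\end{lem}

\begin{proof}
Suppose $V|_I$ has a corner at $p$. A maximizing measure at $p$ is carried by the boundaries of two tight disks, hence by two points. The segment joining them is transversal to $I$ because $V$ is affine on it. Lemma \ref{two} applies to this chord.

Otherwise $V|_I$ has uncountably many slopes, each attained at a single point $p$. At such a point a maximizing measure has exactly two atoms, for three concyclic points in its support would make $V$ affine near $p$. We obtain uncountably many transversal chords, with tight disks and pairwise non-proportional vectors $v'$. If one of the pairs has a second partner, use Lemma \ref{two}. Assume that none has.

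Only countably many directions have thick faces, since the rotations of the interiors of these faces form disjoint open subsets of $\partial B_z$. Discard them. For each remaining $v'$, the face is a segment whose ends are multiples of the ends of the chord. By uncountability, we can choose one which is a limit of others, with the chords converging too.

Let $\tilde\gamma$ be the geodesic tangent to it. Choose its left inverses $\phi_1,\phi_2$ as limits of the functions belonging to the ends of the neighbouring chords. By Lemma \ref{variation}, and after rotating the parameters, we get a variation with $d\phi_1(\dot\gamma)=0$ and $Y$ a nonzero real multiple of $i\zeta$. Each $n_\psi Y$ is a generator, so $\im n_\psi$ does not change sign. It vanishes at $0$. Hence $n_\psi$ is a constant in $[0,1]$, and Lemma \ref{one} applies to $\tilde\gamma$. Its partner at $0$ lifts to $\gamma$, so the pair is persistent for $\gamma$.
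\end{proof}

\begin{defn}
A geodesic $\gamma$ with thick faces is \emph{stable} if the following hold. It belongs to a real-analytic family $\gamma_t$ of geodesics, with two real parameters, that foliates a neighbourhood of each point of $\gamma$. There is a set $\cT$ of left inverses of $\gamma$, extremal on all the $\gamma_t$, whose differentials include the extreme points of every face of $\gamma$.
\end{defn}

A differentiable family gives the variations $\pm\dot\gamma$ together. So a stable geodesic is affine, by Lemmas \ref{variation} and \ref{affine}.

\begin{lem}\label{stable}
A geodesic with a thick face which is not round is stable. If all thick faces in $\Omega$ are round, then every geodesic with a thick face is stable.
\end{lem}

\begin{proof}
\textbf{1. A non-round face makes $\gamma$ affine.} By Lemma \ref{cross}, there is a persistent pair $\phi_1,\phi_2$ at a point $\gamma(0)$ whose chord meets the interior of the face. Let $\mathcal F$ be the set of geodesics on which both are extremal, parametrized by $\phi_1$. For $w\in\T$, take members of $\mathcal F$ through $\Phi^{-1}(0,tw)$ and let $t\downarrow0$. We get a nonzero real generator $Y_w$ with $Y_w(0)\in[0,\infty)w$, such that all $n_\psi Y_w$ are generators.

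No nonzero real multiple of $i\zeta$ has the last property, because $\im n_\psi(0)$ takes both signs. So $Y_w(0)\ne0$, and the positive combination of $Y_w$ and $Y_{-w}$ that vanishes at $0$ is zero. Hence all $n_\psi Y_w$ are real, and $\gamma$ is affine. We identify all its faces with one set $K\subset\mathbb R^2$.

\textbf{2. All extreme points persist.} Let $\cT$ be the set of left inverses that are extremal on all members of $\mathcal F$ sufficiently close to $\gamma$. Consider a pair which is persistent at any point of $\gamma$. By Lemma \ref{separate}, it lies in $\cT$ if its chord crosses transversally a segment joining two points of $k(\cT)$.

Let $E$ be the closure of the set of extreme points of $K$ that lie in $k(\cT)$. Suppose some extreme point $k$ is not in $E$. Let $a,b\in E$ be the ends of the arc of $\partial K\setminus E$ containing $k$. The convex hull of $E$ meets the interior of $K$, so the open segment $(a,b)$ lies in that interior. Choose $k'\in K$ such that $(k,k')$ crosses $(a,b)$ at a point $p$. Choose the point of $\gamma$, and with it the Euclidean structure, so that
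$$|p-k|\,|p-k'|>|p-a|\,|p-b|.$$
Since $V=|n|^2$ at the extreme points $a$ and $b$, this shows that $V$ is not affine on $(a,b)$. Lemma \ref{cross} gives a persistent pair whose chord crosses $(a,b)$. The pair lies in $\cT$, and one end of its chord lies in the excluded arc. This contradiction shows that $E$ contains all extreme points.

Choose $\phi_3\in\cT$ with $n_{\phi_3}(0)\notin\mathbb R$. Near $\gamma'(0)$, the requirement that $\phi_1,\phi_2,\phi_3$ have equal hyperbolic derivatives determines a real-analytic field of directions. So the members of $\mathcal F$ near $\gamma$ form a real-analytic family. By Lemma \ref{affine}, it foliates a neighbourhood of each point of $\gamma$. By analyticity, every member of $\cT$ is extremal on the whole family. The same then holds for the closure of $\cT$. So $\gamma$ is stable.

\textbf{3. The round case.} On an open set of $\zeta$, the faces of $\gamma$ are thick and round. Their circumscribed disks are tight by Lemma \ref{disks}. Let $v'(\zeta)$ be the corresponding vectors, which have thick faces, and let $\tilde\gamma_\zeta$ be the geodesics tangent to them. The functions $n_\psi$ are uniformly Lipschitz, so the affine function $V$ depends on $\zeta$ in a Lipschitz way. Hence so does $v'(\zeta)$.

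Fix a point $\zeta$ at which $v'$ is differentiable. Take variations of $\tilde\gamma=\tilde\gamma_\zeta$ along $\zeta\pm tw$, with $\sigma=t$. For each left inverse of $\tilde\gamma$, the two resulting generators have a sum whose $1$-jet vanishes. So both are real, and $\tilde\gamma$ is affine. All its faces are round, and the inequality in Step 2 shows that this is possible only for a triangle.

Let $\phi_1,\phi_2,\phi_3$ give its vertices, and put $n=n_{\phi_3}$. At each point of $\tilde\gamma$, the circumscribed disk gives the partner $c$ with $|1+n(c-1)|=1$. That is,
\begin{equation}\label{angle}
c=N/\bar N,\qquad N=\pm(1-n)/n .
\end{equation}
Here $N$ is a M\"obius map onto $\HH$. By Lemmas \ref{rotation} and \ref{affine}, the lifts form a real-analytic family which contains $\gamma$ and foliates a neighbourhood of each of its points, and $\gamma$ is affine. At $\zeta$, the extreme points of the face of $\gamma$ are multiples of extreme points of the face of $\tilde\gamma$. So $\phi_1,\phi_2,\phi_3$, suitably normalized, serve as $\cT$.
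\end{proof}

\begin{lem}\label{thick}
If there is a thick face, then $\Omega$ is biholomorphic to some $\G_L$.
\end{lem}

\begin{proof}
Take a stable geodesic $\gamma$, with a non-round face if such faces exist.

\textbf{1. Projective coordinates.} Choose the point of $\gamma$ at which the ellipse of least area containing the face is a circle. It touches the face in three extreme points, given by $\phi_1,\phi_2,\phi_3\in\cT$. It bounds the only supporting disk at points inside their triangle, so this disk is tight. Let $\tilde\gamma$ be the corresponding geodesic, and normalize the $\phi_j$ to be its left inverses.

The $\gamma_t$ are then lifts of partners of $\tilde\gamma$, given by \eqref{angle} with $N$ holomorphic. By Lemma \ref{affine}, the normal parts of the variations of each $\gamma_t$ have a common zero on $\T$. So they include a parabolic generator and no elliptic one. By Lemma \ref{rotation}, $N$ is a local hyperbolic isometry, hence a M\"obius map, and the graphs $\Phi(\gamma_t)$ have a common point in $\T^2$.

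Pass to half-planes so that this point is $(\infty,\infty)$ and $\Phi(\gamma)$ is the diagonal. Now $\Phi=(x,y):\Omega\to\HH^2$, and the $\gamma_t$ are lifts of \emph{lines} $y=\alpha x+\beta$, with $\alpha>0$ and $\beta$ real. Each point of $\HH^2$ lies on exactly one line. Let $U'$ be the interior of the set of $z$ at which $d\Phi$ is invertible and the line through $\Phi(z)$ has a lift through $z$. It is not empty.

Suppose $\psi$ is extremal on the lifts through an open subset of $U'$, and write $\psi=f\circ\Phi$ locally. By analytic continuation in $\alpha$ and $\beta$, the Schwarzian derivative of $f$ vanishes along all complex lines. The homogeneous expansion of $f$ is therefore $f_0+f_1/(1-f_2/f_1)$. As $f_3=f_2^2/f_1$ is a polynomial, $f_1$ divides $f_2$. So $f$ is fractional linear. Being real on an open family of real lines, it has real coefficients. Up to an automorphism of $\HH$, therefore, $\psi$ is one of the functions
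$$\psi_k=\frac{x+k_1(y-x)}{1-k_2(y-x)},\qquad k\in\mathbb R^2 .$$

Let $K_0$ be the compact set of all $k$ for which $\psi_k$ belongs to $\cS$, read with values in $\HH$. It contains $(0,0)$ and $(1,0)$, and a third point not collinear with them. On a line, $\psi_k$ is a real M\"obius map with determinant
$$\kappa_k=1+k_1(\alpha-1)-k_2\beta .$$
So $\Phi$ maps $\Omega$ into
$$T=\{(x,\alpha x+\beta):x\in\HH,\ (\alpha,\beta)\in D\},\qquad D=\{\kappa_k>0\text{ for all }k\in K_0\}.$$
The set $D$ is open and convex. The functions $\psi_k$, $k\in K_0$, are extremal on every lifted line. Their differentials are proportional to $dx+n(dy-\alpha\,dx)$, with $n=(k_1+k_2x)/\kappa_k$. We call the convex hull of these values of $n$ the \emph{model face}. It is thick, it varies continuously on $T$, and it is contained in the face of any lift.

Let $U$ be the set of points of $U'$ at which the face of the lifted line equals the model face. By Lemma \ref{affine}, $U$ is a union of lifted lines. At a point of $U$, the line and a tight supporting disk at the centroid of the model face give two unit vectors. Their images under $d\Phi$ are uniformly independent over compact subsets of $T$. Hence
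\begin{equation}\label{compare}
\|v\|\le C\,|d\Phi(v)|\quad\text{on }\overline U,
\end{equation}
with $C$ locally bounded on $T$. Closures are taken in $\Omega$.

\textbf{2. The set $U$ is all of $\Omega$.} Let $z\in\overline{U'}$ with $d\Phi(z)$ invertible. The line through $\Phi(z)$ lifts through $z$ by normal families. We claim that \emph{if this lift is stable, then $z\in U$}.

By Lemma \ref{separate}, the direction field of its family agrees with that of the lines at the points of $U'$ near $z$. By real analyticity, the two fields agree on a neighbourhood of $z$, and $\phi_1,\phi_2$ are extremal on the family. So the family consists of lifted lines and $z\in U'$. By Step 1, its set $\cT$ consists of functions $\psi_k$, up to automorphisms. This proves the claim.

Thus $U$ contains $\gamma$. It remains to check stability at points of $\overline U$ and at points near $U$, for then $U$ is closed and open. If all thick faces are round, this is Lemma \ref{stable}.

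Otherwise, the model faces are projective images of the face of $\gamma$, so they are not triangles. Given a lifted line in $\overline U$, choose a point on it at which the model face is not round. The function $V$ of the model face has two points of differentiability with different supporting disks. These disks are limits of tight supporting disks at points of $U$. So they contain the true face and are supporting disks for it. Hence the true face is not round, and the line is stable by Lemma \ref{stable}.

Finally, the faces of lifted lines near a line in $U$ converge to the face of that line, since they contain the model faces and are upper semi-continuous. A thick limit of round faces is round. So these nearby lines also have non-round faces and are stable.

\textbf{3. Conclusion.} By \eqref{compare} and Lemma \ref{complete}, $\Phi:\Omega\to T$ is a local biholomorphism through which every smooth path lifts. As $T$ is homeomorphic to $\HH\times D$, it is simply connected. So $\Phi$ is biholomorphic.

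Choose $k$ in the interior of the convex hull of $K_0$, and use the coordinates $x'=\psi_k$ and $y'=(y-x)/(1-k_2(y-x))$. The lines become $y'=\alpha'x'+\beta'$, where $(\alpha',\beta')=(\alpha-1,\beta)/\kappa_k$ runs over a bounded open convex set. Put $p=(x'-i)/(x'+i)$ and $s=2y'/(x'+i)$. Then
$$s=(\alpha'-i\beta')+(\alpha'+i\beta')p,$$
and $T$ becomes a domain $\G_L$.
\end{proof}

\subsection{No thick faces}

\begin{lem}\label{thin}
If there is no thick face, then $\Omega$ is biholomorphic to $\D^2$.
\end{lem}

\begin{proof}
\textbf{1. A geodesic never has exactly one partner.} All $n_\psi$ are now real, hence constant. They lie in $[0,1]$ if there is a partner. Suppose that, for some pair $\Phi$ with $d\Phi(z)$ invertible, exactly two graphs lift through $z$. Lemma \ref{one} applies to both lifts and gives two points $P,P'\in\T^2$. They are distinct, since they lie on different graphs through one point of $\D^2$.

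Let $U$ be the interior of the set of points with the following property: $d\Phi$ is invertible and exactly two graphs lift, one passing through $P$ and the other through $P'$. Apply Lemma \ref{one} to the partners of the two lifts through $z$. This shows that $z\in U$. Now apply it to a lift through a point of $U$. The common point it provides must be $P$ or $P'$, because a two-parameter family of graphs has at most one common point. So $U$ contains both lifts through each of its points.

Let $O\subset\D^2$ be the set where the graphs through $P$ and through $P'$ differ. These graphs form two transversal foliations of $O$, and their leaves lift to $U$. So $U$ covers a component of $O$. If $P$ and $P'$ share a coordinate, then $O=\D^2$. Otherwise we may take $P=(0,\infty)$ and $P'=(\infty,0)$ in half-plane coordinates, and the components are $\{\pm\im xy>0\}$.

In every case the component is simply connected and contains a graph passing through neither $P$ nor $P'$. An example is $y=1-1/(x-1)$, or its mirror image. That graph lifts into $U$, a contradiction.

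\textbf{2. The pair is unique.} Fix $z$. By (A), a full form has only two contact points up to rotation, since three would give a thick face. This pair depends continuously on the form. By Step 1, each such pair $u_1,u_2$ admits three unit vectors $v_{c_i}$.

Let $Q^0=\frac13\sum Q_{v_{c_i}}$. For $u=au_1+bu_2\in B_z$, the three numbers $1-|a+bc_i|^2$ are non-negative. Hence
$$|ab|+\big|1-|a|^2-|b|^2\big|\le C(1-Q^0(u)).$$
So every full form near $Q^0$ has the same pair, and there are only countably many pairs.

For $W\ge0$, let $Q(W)$ maximize $\langle W,Q\rangle+\log\det Q$ on $\cQ_z$. It is full and depends continuously on $W$. So its pair $u_1,u_2$ is constant. By Lagrange's principle and concavity, $Q(W)$ is also the maximizer on the larger set $\{Q\ge0:Q(u_1),Q(u_2)\le1\}$. Take $W=R|u_1+\bar cu_2|^2$ and let $R\to\infty$. Then $Q(W)\to Q_{v_c}$. Thus $\|v_c\|=1$ for all $c\in\T$, and the graph of every rotation about $0$ lifts through $z$.

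It follows that, for $f\in R(X)$, the homogeneous parts of $f\circ\Phi^{-1}$ are bounded by $\|f\|$ on $\T^2$. So the Taylor series converges on $\D^2$. As in Lemma \ref{complete}, $\Phi^{-1}$ extends to a map $h:\D^2\to\Omega$. By the identity theorem, $h$ and $\Phi$ are inverse to each other.
\end{proof}

Lemmas \ref{complete}, \ref{thick} and \ref{thin} prove the direct half of the Classification Theorem. The converse is And\^o's theorem and the Dilation Theorem. \qed

\section{Epilogue}

\begin{enumerate}
\item Rational dilation fails on every rationally convex compact set in $\C^2$ whose interior has a component that is not contractible. It also fails whenever $d\ge3$ and the interior is nonempty, which recovers the failures in \cite{MR,Penta,Sym} for the domains named in the Introduction.

\item The surface of \cite{KM2} is biholomorphic to $\{(x,y)\in\HH^2:\im xy>0\}$. In the coordinates $(x,xy)$, this is the domain $T$ of Lemma \ref{thick} for a set $K_0$ of three points. So it is $\G_L$ for a triangle $L$. That surface and the symmetrized bidisk thus belong to one family, and the theorem shows that only the bidisk lies outside it.

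\item The theorem classifies the domains that can occur. It does not decide which compact sets with such an interior have rational dilation, and it says nothing about sets without interior. The proof uses representations on infinite dimensional spaces in Lemma \ref{local}. We do not know whether matrices alone would suffice.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Ag85} J. Agler, \emph{Rational dilation on an annulus}, Ann. of Math. 121 (1985).

\bibitem{Ag90} J. Agler, \emph{On the representation of certain holomorphic functions defined on a polydisc}, Oper. Theory Adv. Appl. 48 (1990).

\bibitem{AgInv} J. Agler, \emph{Operator theory and the Carath\'eodory metric}, Invent. Math. 101 (1990).

\bibitem{AHR} J. Agler, J. Harland and B. J. Raphael, \emph{Classical function theory, operator dilation theory, and machine computation on multiply-connected domains}, Mem. Amer. Math. Soc. 191 (2008).

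\bibitem{AY} J. Agler and N. J. Young, \emph{A commutant lifting theorem for a domain in $\C^2$ and spectral interpolation}, J. Funct. Anal. 161 (1999).

\bibitem{Ando} T. And\^o, \emph{On a pair of commutative contractions}, Acta Sci. Math. (Szeged) 24 (1963).

\bibitem{AFJS} A. Arias, T. Figiel, W. B. Johnson and G. Schechtman, \emph{Banach spaces with the $2$-summing property}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{Arv} W. Arveson, \emph{Subalgebras of $C^*$-algebras II}, Acta Math. 128 (1972).

\bibitem{BM} B. Bagchi and G. Misra, \emph{Contractive homomorphisms and tensor product norms}, Integral Equations Operator Theory 21 (1995).

\bibitem{BG} J. A. Ball and M. D. Guerra Huam\'an, \emph{Test functions, Schur--Agler classes and transfer-function realizations: the matrix-valued setting}, Complex Anal. Oper. Theory 7 (2013), arXiv:1109.3795.

\bibitem{BP} E. Berkson and H. Porta, \emph{Semigroups of analytic functions and composition operators}, Michigan Math. J. 25 (1978).

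\bibitem{BPSR} T. Bhattacharyya, S. Pal and S. Shyam Roy, \emph{Dilations of $\Gamma$-contractions by solving operator equations}, Adv. Math. 230 (2012).

\bibitem{BS} T. Bhattacharyya and H. Sau, \emph{Holomorphic functions on the symmetrized bidisk - realization, interpolation and extension}, J. Funct. Anal. 274 (2018).

\bibitem{DM05} M. A. Dritschel and S. McCullough, \emph{The failure of rational dilation on a triply connected domain}, J. Amer. Math. Soc. 18 (2005).

\bibitem{DM07} M. A. Dritschel and S. McCullough, \emph{Test functions, kernels, realizations and interpolation}, arXiv:math/0612608.

\bibitem{GMMR} R. Gupta, A. Mal, G. Misra and S. K. Ray, \emph{A two-dimensional subspace of $\ell_\infty^3$ has a unique operator space structure if and only if it is isometric to $\ell_\infty^2$}, arXiv:2610.26738.

\bibitem{KM1} \L. Kosi\'nski and J. E. McCarthy, \emph{Totally geodesic sets and Carath\'eodory geometry in the polydisk}, arXiv:2611.28931.

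\bibitem{KM2} \L. Kosi\'nski and J. E. McCarthy, \emph{Extension sets and Ando sets in the tridisk}, arXiv:2612.29832.

\bibitem{MR} S. Mandal and S. K. Ray, \emph{Failure of rational dilation on the tetrablock via Parrott homomorphisms}, arXiv:2609.37698.

\bibitem{Mey} R. Meyer, \emph{Finite dimensional quotients of commutative operator algebras}, arXiv:funct-an/9710001.

\bibitem{MPV} G. Misra, A. Pal and C. Varughese, \emph{Contractivity and complete contractivity for finite dimensional Banach spaces}, arXiv:1604.01872.

\bibitem{Par70} S. Parrott, \emph{Unitary dilations for commuting contractions}, Pacific J. Math. 34 (1970).

\bibitem{Par78} S. Parrott, \emph{On a quotient norm and the Sz.-Nagy--Foia\c s lifting theorem}, J. Funct. Anal. 30 (1978).

\bibitem{Pau} V. I. Paulsen, \emph{Representations of function algebras, abstract operator spaces, and Banach space geometry}, J. Funct. Anal. 109 (1992).

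\bibitem{Pis} G. Pisier, \emph{Introduction to operator space theory}, Cambridge University Press, 2003.

\bibitem{Penta} \emph{On rational dilation on two domains associated with the $\mu$-synthesis}, arXiv:2612.14194.

\bibitem{Sym} \emph{Failure of rational dilation on the symmetrized $d$-disc for $d\ge3$ and generalization}, arXiv:2612.40098.

\end{thebibliography}

\end{document}
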